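\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem~\ref{thm:final}}
\numberwithin{equation}{section}

\newcommand{\defn}{\textbf}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fin}{\mathfrak{i}}
\newcommand{\spann}[1]{\langle #1\rangle}

\title[Odd $p$-groups with isomorphic modular group algebras]
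{Finite $p$-groups of odd order\\ with isomorphic modular group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime and $F$ any field of characteristic $p$. We prove that
finite $p$-groups $G$ and $H$ with $FG\cong FH$ have isomorphic abelian normal
subgroups with isomorphic quotients. Nothing is assumed about their class,
exponent or order. In particular, the derived lengths of $G$ and $H$ differ by
at most one. The abelian subgroups are the derived subgroups of explicit
central products, and the modular isomorphism problem has a positive answer
for $G$ whenever no such non-abelian central product is normal in $G$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

How much of a finite $p$-group survives in its group ring depends heavily on
the coefficients. Over the $p$-adic integers everything does, by the theorem of
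Roggenkamp and Scott~\cite{RS} and Weiss~\cite{Weiss}. The corresponding
question in characteristic $p$ is recorded by Brauer~\cite{Brauer}:
\begin{description}
\item[Modular Isomorphism Problem]
Suppose that the finite $p$-groups $G$ and $H$ have isomorphic group algebras
over a field $F$ of characteristic $p$. Are $G$ and $H$ isomorphic?
\end{description}
Garc\'ia-Lucas, Margolis and del R\'io~\cite{GLMdR} gave counterexamples for
$p=2$. Garc\'ia-Mart\'inez~\cite{GM} then showed that the analogue for
restricted enveloping algebras fails in every positive characteristic. For
groups of odd order the problem is open, and one would like to know how far
apart $G$ and $H$ can be.

The published results valid for arbitrary groups recover either small
quotients or individual abelian sections (see the survey~\cite{Margolis}). Write
$D_i(G)$ for the dimension subgroups of Jennings~\cite{Jennings}. Sandling
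\cite{Sandling} proved that $\Fp G$ determines $G/G'^p\gamma_3(G)$. For odd $p$
it also determines $G/D_4(G)$, by Hertweck~\cite{Hertweck}, and $G/D_p(G)$, by
a recent theorem of Tuzzolo~\cite{Tuzzolo}. The latter settles the problem for
groups of exponent $p$ and class less than $p$. Further invariants which
distinguish odd from even characteristic were found in~\cite{GLdRS} for groups
with cyclic derived subgroup. All the quotients just listed have class and
exponent bounded in terms of $p$.

We show that for odd $p$ the group algebra determines the whole group, except
possibly for the way in which one abelian normal subgroup is attached.

\begin{thmA}
Let $F$ be a field of characteristic $p>2$ and let $G$ and $H$ be finite
$p$-groups with $FG\cong FH$. Then there are normal subgroups $N$ of $G$ and
$L$ of $H$ such that
\[
N'\cong L'\ \text{ is abelian},\qquad G/N'\cong H/L'.
\]
Each of $N$ and $L$ is a central product of an abelian group and of
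two-generated groups with metacyclic central quotient. Given a maximal
elementary abelian normal subgroup $E$ of $G$, one can take $N\le C_G(E)$.
\end{thmA}

It follows that $FG$ determines the derived length of $G$ up to an error of
one. It determines $G$ itself when $N$ is forced to be abelian, for example for
all groups of exponent~$p$. The theorem does not settle the modular isomorphism
problem for odd primes.

The proof compares the gradings that $G$ and $H$ define on the common algebra.
Section~\ref{sec:prelim} collects facts on $p$-central groups.
Section~\ref{sec:aligned} shows how an approximate agreement of the two
gradings can be refined by one step of index $p$, with no loss of precision.
This is used in Section~\ref{sec:central} to reach a $p$-central subgroup, and
in Section~\ref{sec:meta} to reach a metabelian one.
Section~\ref{sec:abelian} recovers one more abelian layer, and
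Section~\ref{sec:fields} proves the main theorem. Section~\ref{sec:concl}
describes what is left open.

\section{Preliminaries}\label{sec:prelim}

From now on $p$ is odd, $k$ is an algebraic closure of $\Fp$, and $W$ is its
ring of Witt vectors. We write $(x,y)=xyx^{-1}y^{-1}$ in a group, and
$[a,b]=(\ad a)(b)=ab-ba$ and $\Inn(u)(a)=uau^{-1}$ in an algebra. The
augmentation is $\eps$, and $\Delta(X)$ is the augmentation ideal of $kX$.

A finite $p$-group $N$ is \defn{$p$-central} if its elements of order $p$ are
central. By Alperin's theorem~\cite[III.12.1]{Huppert}, if $E$ is maximal among
the elementary abelian normal subgroups of a $p$-group $G$, then
$\Omega_1(C_G(E))=E$. In particular $C_G(E)$ is $p$-central.

Let $N$ be $p$-central and put $\Omega_j=\Omega_j(N)$, with $\Omega_j=1$ for
$j\le0$. Then $\Omega_j$ has exponent at most $p^j$ and $N/\Omega_j$ is
$p$-central~\cite{Buckley}. Hence $(\Omega_j,N)\le\Omega_{j-1}$. Modulo
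$\Omega_{j-2}$ these commutators are central of order at most $p$, and $p$
divides $\binom p2$. Therefore the $p$-th power map induces an injective
homomorphism $\Omega_j/\Omega_{j-1}\to\Omega_{j-1}/\Omega_{j-2}$ for $j\ge2$,
and
\begin{equation}\label{eq:power}
(c^p,g)\equiv(c,g)^p \pmod{\Omega_{j-2}}\qquad\text{whenever }(c,g)\in\Omega_j .
\end{equation}
Thus, if $(c,g)$ has order $p^j>1$, then $(c^p,g)$ has order $p^{j-1}$. In
particular, every non-central $g$ admits a commutator $(c,g)$ of order $p$.

Give $n-1$ the \defn{weight} $1/o$ when $n\in N$ has order $o>1$. Let
$kN_{\ge w}$ be the span of the products of such elements of total weight at
least $w$, and let $T(N)$ be the associated graded algebra. It is described by
the argument of Jennings and Quillen~\cite{Jennings,Quillen}. Since $p>2$, a
commutator has weight larger than the sum of the weights of its entries, so
$T(N)$ is commutative. It is thus a quotient of the restricted enveloping
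algebra of the abelian restricted Lie algebra
$\bigoplus_jk\otimes\Omega_j/\Omega_{j-1}$, and the two have the same dimension
$|N|$. Hence there are $x_1,\dots,x_d\in N$, of orders $o_1,\dots,o_d$, with
\begin{equation}\label{eq:T}
T(N)=k[t_1,\dots,t_d]/(t_1^{o_1},\dots,t_d^{o_d}),
\end{equation}
where $t_i$ is the class of $x_i-1$ and has weight $1/o_i$. We shall use the
following consequences.
\begin{enumerate}[label=(W\arabic*)]
\item If $a$ has weight exactly $w$ and $ow<1$, then $a^o$ has weight exactly
$ow$.
\item If $X\le N$, then $T(X)$ is a subalgebra of $T(N)$, over which $T(N)$ is
free.
\item Let $\mathfrak p=\{a\in T(N):a^p=0\}$. Then $z\mapsto z-1$ induces an
isomorphism $k\otimes\Omega_1\cong\mathfrak p/\mathfrak p\,T(N)_{>0}$.
\end{enumerate}

The next lemma combines the $p$-adic logarithm, used as in~\cite{Oliver}, with
Higman's argument on torsion units~\cite{Higman}.

\begin{lemma}\label{lem:log}
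Let $P$ be a finite $p$-group with centre $Z$. If $u\in kZ$ lies in the derived
subgroup of $(kP)^\times$, then $u\in Z$.
\end{lemma}

\begin{proof}
Let $\tau$ be the projection of $W[1/p]P$ onto $W[1/p]Z$ along the non-central
elements. It satisfies $\tau(ab)=\tau(ba)$. The logarithm is additive on
$1+\operatorname{rad}(WP)$ modulo additive commutators~\cite[Chapter~2]{Oliver},
so $\tau\circ\log$ is a homomorphism.

Lift $u$ to $\hat u\in WZ$. Then $\hat u=c(1+py)$, with $c$ a product of
commutators and $y\in WP$. Hence $\log\hat u=\tau\log(1+py)\in pWZ$. The lift
$v=\hat u\exp(-\log\hat u)$ of $u$ has logarithm zero, so its order is a power
of $p$. By Fourier inversion on $Z$, its coefficients $v_z$ lie in
$W\cap\ZZ[1/p,\mu_{p^\infty}]$, which is $\ZZ$ because $W$ is unramified.
Parseval's identity gives $\sum v_z^2=1$. As $\eps(u)=1$, we get $v\in Z$.
\end{proof}

\section{Aligned pairs}\label{sec:aligned}

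Until the end of Section~\ref{sec:abelian} we fix finite $p$-groups $G$ and $H$
with $kG\cong kH$. After rescaling we may assume that $H\subseteq1+\Delta(G)$
is a second basis of $A\coloneqq kG$.

Let $N\unlhd G$ and $L\unlhd H$. For a coset $q\in G/N$ let $\pi_q$ be the
projection of $A$ onto the span of $q$, along the other cosets. Define
$\tilde\pi_q$ similarly for $q\in H/L$. Let $I\subseteq\Delta(G)$ be an ideal
of $A$, and let $C\le N$ be normal in $G$. We say that $(N,L)$ is
\defn{$(I,C)$-aligned} if, for some identification of the groups $G/N$ and
$H/L$:
\begin{enumerate}[label=(A\arabic*)]
\item $\pi_q$ and $\tilde\pi_q$ preserve every $I^j$ and induce the same map on
$\gr A=\bigoplus_jI^j/I^{j+1}$;
\item $C\subseteq kL+I^2$.
\end{enumerate}
The pair $(G,H)$ is always aligned. By (A1), the ideal $I$ is generated by
$I\cap kN$ and also by $I\cap kL$, and $kN+I=kL+I$. Therefore
\begin{equation}\label{eq:ideal}
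I\subseteq\Delta(N)A=\Delta(L)A .
\end{equation}
So $N$ and $L$ determine each other, even if $H$ is replaced by a conjugate
under $A^\times$. Let $x$ and $y$ lie in the spans of the cosets $q$ and $r$ of
$L$. The components of $x$ other than $\pi_q(x)$ lie in $I$, and likewise for
$y$, so
\begin{equation}\label{eq:mult}
\pi_{qr}(xy)\equiv\pi_q(x)\,\pi_r(y)\pmod{I^2}.
\end{equation}

Put $B\coloneqq kN$. Inside $B$ we write $I^j$ for $I^j\cap B=(I\cap B)^j$. The
map $\theta\coloneqq\pi_1\colon kL\to B$ is an isomorphism of filtered vector
spaces. Write $\theta^{-1}(x)=x+o(x)$, with $\pi_1o(x)=0$. Then
$o(I^j)\subseteq I^{j+1}$ by (A1), and $o(kC)\subseteq I^2$ by (A2). In
particular, for $C=N$ the notion of alignment is symmetric in $G$ and $H$. The
product of $kL$, transported to $B$, is
\[
x*y=xy+\pi_1\bigl(o(x)o(y)\bigr).
\]
The error is quadratic in $o$, and this is why precision is not lost in the
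induction. The two products have the same augmentation and the same powers of
$I$, and they agree on $\gr B$.

Let $\delta$ be a derivation of $(B,*)$. Then $\delta(I^j)\subseteq I^{j-1}$,
and the formula for $*$ gives
\begin{equation}\label{eq:defect}
\delta(xy)-\delta(x)y-x\delta(y)\in
\begin{cases}
I^{i+j+1}&\text{if }x\in I^i,\ y\in I^j,\\
I^3&\text{if }x,y\in kC,\\
I^4&\text{if }C=N\text{ and }\delta(I)\subseteq I.
\end{cases}
\end{equation}

Let $N_1\unlhd G$ have index $p$ in $N$, and let $\chi\colon N\to\Fp$ be a
homomorphism with kernel $N_1$. It is $G$-invariant. It defines a derivation
$D$ of $B$ by $D(n)=\chi(n)n$, with eigenspaces $B_\lambda$ for
$\lambda\in\Fp$. For a linear map $\delta\colon B\to B$, let $\delta_\lambda$
be its component which sends each $B_\mu$ into $B_{\mu+\lambda}$.

We call $N_1$ \defn{admissible} if there is a subgroup $Y\le C\cap N_1$ such
that $I\cap B$ is generated by elements of $kY$ and the following hold for
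every derivation $\delta$ of $(B,*)$.
\begin{enumerate}[label=(D\arabic*)]
\item $\delta(y)\in kY+[B,y]+I$ for all $y\in kY$.
\item If $\lambda\ne0$, then $\delta_\lambda=\ad a+\eta$ with $a\in B_\lambda$,
$\eta(B)\subseteq I$ and $\eta(kY)\subseteq I^2$. If $\delta(I)\subseteq I$,
one can also arrange that $\eta(kC)\subseteq I^2$.
\item If $a\in B$ and $[a,kC]\subseteq I^2$, then $a\in B_0+I$.
\end{enumerate}

\begin{proposition}\label{prop:step}
Let $(N,L)$ be $(I,C)$-aligned and let $N_1$ be admissible. After conjugating
$H$ by a unit, there is $L_1\le L$ such that $(N_1,L_1)$ is
$(I,C\cap N_1)$-aligned.
\end{proposition}

\begin{proof}
For a homomorphism $\psi\colon L\to(k,+)$, let $D_\psi$ be the derivation of
$(B,*)$ given by $D_\psi\theta(l)=\psi(l)\theta(l)$. These derivations commute.
The form $\eps D$ vanishes on $I$, so
$\tilde\chi(l)\coloneqq\eps D\theta(l)$ is a non-zero homomorphism $L\to k$.
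Put $\tilde D\coloneqq D_{\tilde\chi}$ and $U\coloneqq\tilde D-D$, so that
$\eps U=0$. By (D2) we have
$\eps[D,D_\psi]=\sum_\lambda\lambda\,\eps(D_\psi)_\lambda=0$. Hence
\[
\eps D_\psi U=\eps[D_\psi,U]=\eps[D,D_\psi]=0 .
\]
The common kernel of $\eps$ and all the $\eps D_\psi$ is
$\Delta(N)*\Delta(N)$. Therefore
\begin{equation}\label{eq:nil}
U(B)\subseteq\Delta(N)^2 .
\end{equation}

We first show that $\tilde D$ preserves $I$. The ideals containing $I$ are the
same for both products. Let $\fb$ be the smallest of them which is stable under
$\tilde D$. It is reached from $I$ by repeatedly adjoining the images under
$\tilde D$ of a set of generators. By (D1), and since $\eps\tilde D=\eps D$
vanishes on $kY$, it is generated by elements of $\Delta(Y)$. So $\fb$ is
nilpotent and $D$-stable. Moreover $\fb*\fb=\fb^2$, since both contain $I^2$.
The two products coincide on $\Lambda\coloneqq B/\fb^2$, and $D$ and $\tilde D$
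induce derivations of $\Lambda$.

Consider the restricted Lie algebra of derivations of $\Lambda$ preserving
$\fb$. Let $\fin$ consist of the inner derivations, and let $\fn$ consist of
those which map $\Lambda$ into $\fb$ and kill $\fb$. Both are restricted
ideals, and the composite of two elements of $\fn$ is zero. For
$\delta=\tilde D$, the maps $\eta$ of (D2) induce elements of $\fn$, because
they take values in $I$ and kill the generators of $\fb$. So $D$ and $\tilde D$
commute modulo $\fin+\fn$. Both satisfy $X^{p^e}=X$ for some $e\ge1$, hence so
does $U$ modulo $\fin+\fn$. But $U$ is nilpotent on $\Lambda$ by
\eqref{eq:nil}. Thus
\[
U\in\fin+\fn .
\]
It follows that $I+\fb^2$ is $\tilde D$-stable, so $\fb=I+\fb^2$ and $\fb=I$.
It also follows that $\tilde D^p-\tilde D\in\fin+\fn$. Composing with $\eps$
shows that $\tilde\chi$ takes values in $\Fp$, and so $\tilde D^p=\tilde D$.

Next we remove the inner part. Now $\Lambda=B/I^2$, and the second half of (D2)
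gives
\[
\tilde D\equiv D+\eta_0+\eta\pmod{\fin}.
\]
Here $\eta_0\in\fn$ commutes with $D$, while $\eta\in\fn$ kills $kC$ and has no
component of degree $\lambda=0$. Jacobson's formula gives
$(D+\nu)^p=D+(\ad D)^{p-1}\nu$ for $\nu\in\fn$. So $D_1\coloneqq D+\eta$
satisfies $D_1^p=D_1$, and $\tilde D=\tilde D^p=D_1+\ad a$ for some
$a\in\Lambda$. The operator $S(x)=D_1(x)+ax$ satisfies
\[
S(xy)=S(x)y+xD_1(y)=\tilde D(x)y+xS(y),
\]
and so does $S^p$. Hence $S^p-S$ is multiplication by a central element $b$,
and this multiplication commutes with $S$. Choose $b_1\in k[b]$ with
$b_1^p-b_1=b$ and replace $a$ by $a-b_1$. Then $S^p=S$, so the eigenvectors of
$S$ span the local algebra $\Lambda$, and one of them is a unit $u$. The
displayed identities give $\tilde D=\Inn(u)D_1\Inn(u)^{-1}$.

Conjugate $H$ by a lift of $u^{-1}$ to $kL$. This changes neither the
$\tilde\pi_q$ nor the product $*$, and afterwards
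\[
\tilde D=D+\eta\quad\text{on }\Lambda .
\]
In particular $\tilde D$ and $D$ agree on $\gr B$, which is generated in
degrees $0$ and $1$.

Let $h\in H$ lie in the coset $q$, and write $\pi_q(h)=gv$ with $g\in G$ and
$v\in B^\times$. By \eqref{eq:mult}, $h$ acts on $\Lambda$ as $\Inn(gv)$. This
automorphism fixes the form $\eps D$. So $\tilde\chi$ is $H$-invariant,
$L_1\coloneqq\ker\tilde\chi$ is normal in $H$, and $\Inn(gv)$ commutes with
$\tilde D$. Since $\Inn(g)$ commutes with $D$, the element
$c\coloneqq\tilde D(v)v^{-1}$ of $\Lambda$ satisfies
\[
\tilde D-\ad c=\Inn(v)\tilde D\Inn(v)^{-1}=D+\Inn(g)^{-1}\eta\Inn(g).
\]
Thus $\ad c$ lies in $\fn$ and kills $kC$. In $B/I$ the element $c$ is
therefore central, $Dc=0$ by (D3), and $Dv=cv$. From $D^p=D$ we get $c^p=c$, so
$c\in\Fp$ modulo $I$. Hence every $h\in H$ is congruent modulo $I$ to a unit
supported on a single coset of $N_1$. This defines a homomorphism $H\to G/N_1$.
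It lifts the identification $H/L=G/N$ and is given on $L$ by $\tilde\chi$, so
it induces $H/L_1\cong G/N_1$.

The projection onto the span of $hL_1$ is
\[
x\longmapsto h\cdot\theta^{-1}(1-\tilde D^{p-1})\theta\bigl(h^{-1}\tilde\pi_q(x)\bigr).
\]
It preserves the filtration, and on $\gr A$ it is the projection belonging to
the corresponding coset of $N_1$. This is (A1). If $x\in C\cap N_1$, then
$\tilde Dx\in I^2$, so $x\equiv\theta^{-1}(1-\tilde D^{p-1})x\in kL_1$ modulo
$I^2$. This is (A2).
\end{proof}

\section{Descent to a $p$-central subgroup}\label{sec:central}

\begin{lemma}\label{lem:first}
Let $E\unlhd G$ be elementary abelian, $I=\Delta(E)A$ and $C=C_G(E)$. If
$(N,L)$ is $(I,C)$-aligned, then every $N_1\unlhd G$ of index $p$ in $N$ which
contains $C$ is admissible.
\end{lemma}

\begin{proof}
We take $Y=C$. We have $\gr B=\bigoplus_{\bar g\in N/E}S\bar g$, where
$S=\gr kE$ is the symmetric algebra of $S_1=k\otimes E$ modulo the $p$-th
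powers of linear forms, and $\bar gt=g(t)\bar g$. Put
$M\coloneqq\bigoplus_{g\notin C}S\bar g$. For each coset $gC\neq C$ choose
$t_g\in S_1$ with $z_g\coloneqq g(t_g)-t_g\ne0$. Then
$[b\bar g,t_g]=bz_g\bar g$ for $b\in S$. Multiplication by $z_g$ is injective
on $S_0$ and on $S_1$, because $p>2$. In particular no non-zero element of
$M_0$ commutes with $S$, which proves (D3).

Let $\delta$ be a derivation of $(B,*)$. For $n\in N$ let $\delta^\sharp(n)$ be
the part of $\delta(n)$ supported outside $Cn$. The $I^j$ are graded by $N/C$,
so $\delta^\sharp$ also satisfies \eqref{eq:defect}. We claim that, after
subtracting some $\ad a$ with $a$ supported outside $C$,
\begin{equation}\label{eq:claim}
\delta^\sharp(B)\subseteq I,\qquad\delta^\sharp(kC)\subseteq I^2 .
\end{equation}
This gives (D1). It also gives (D2), since
$\delta_\lambda=\delta^\sharp_\lambda$ for $\lambda\ne0$.

Suppose that $\delta^\sharp(I^j)\subseteq I^{j+r}$ for all $j$, where
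$r\in\{-1,0\}$. This holds for $r=-1$. By \eqref{eq:defect}, $\delta^\sharp$
induces a derivation $\partial$ of $\gr B$ of degree $r$. For $t\in S_1$ let
$b(t)\in S_{r+1}$ be the coefficient of $\bar g$ in $\partial t\in M$. Applying
$\partial$ to $t_g^p=0$ and to $tt_g=t_gt$ gives
\[
b(t_g)\,z_g^{p-1}=0,\qquad b(t)\,z_g=b(t_g)\,(g(t)-t).
\]
The first identity gives $b(t_g)=a_{\bar g}z_g$ with $a_{\bar g}\in S_r$, where
$S_{-1}=0$. The second then gives $b(t)=a_{\bar g}(g(t)-t)$. So $\partial$
agrees on $S$ with $\ad(\sum a_{\bar g}\bar g)$.

For $r=-1$ this says that $\partial=0$, so we may take $r=0$. After subtracting
an inner derivation, $\partial$ kills $S$. Then
$\partial(\bar n)\bar n^{-1}\in M_0$ commutes with $S$, so it vanishes. We now
have $\delta^\sharp(I^j)\subseteq I^{j+1}$ for all $j$.

For $c\in C$ let $\alpha(c)\in M_1$ be the class of $\delta^\sharp(c)c^{-1}$.
Fix a coset $gC\ne C$, lift $t_g$ to $x\in\Delta(E)$, and let $\beta\in M_2$ be
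the class of $\delta^\sharp(x)$. From $cx=xc$ and the second case of
\eqref{eq:defect} we get $[\alpha(c),t_g]=\beta-c\beta c^{-1}$. In the summand
$S\otimes k[gC/E]$ of $M$ this reads
\[
z_g\,\alpha(c)=\beta-c\beta c^{-1}.
\]
The group $C$ acts on the second tensor factor only. Apply a linear left
inverse of $z_g\colon S_1\to S_2$ to the first factor, and sum over the cosets.
We obtain $a\in M_1$ with $\alpha(c)=a-cac^{-1}$ for all $c\in C$. Subtracting
$\ad$ of a lift of $a$ yields \eqref{eq:claim}.
\end{proof}

The roles of $G$ and $H$ have not been symmetric so far, because $I$ is defined
in terms of $G$. The next result allows us to exchange them.

\begin{proposition}\label{prop:partner}
Let $N\unlhd G$ be $p$-central, $E=\Omega_1(N)$ and $I=\Delta(E)A$. Suppose
that $(N,L)$ is $(I,N)$-aligned. Then:
\begin{enumerate}
\item $L$ is $p$-central, and there is an isomorphism $T(L)\cong T(N)$ which is
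induced by $\theta$ in weights less than $2/p$;
\item if $C_G(E)=N$, then $C_H(\Omega_1(L))=L$;
\item if $N'$ and $L'$ are abelian, then $N'\cong L'$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Identify $kL$ with $(B,*)$. The two products agree modulo $I^4$. With the
notation of \eqref{eq:T}, let $\Phi_w$ be the span of the $*$-products of the
elements $x_i-1$ of total weight at least $w$. The $*$-powers
$u_i\coloneqq(x_i-1)^{*\,o_i/p}$ generate $I$, so $I^j\subseteq\Phi_{j/p}$.
Hence $\Phi_w=kN_{\ge w}$ for $w\le4/p$, and the graded algebra of $\Phi$ is
commutative. Moreover
\begin{equation}\label{eq:up}
(x_i-1)^{*\,o_i}=u_i^{*\,p}\in I^{p+1}\subseteq\Phi_{1+1/p}.
\end{equation}
So this graded algebra is a quotient of $T(N)$, and by dimension it equals
$T(N)$. As in (W1), if $l\in L$ has order $o$, then $l-1\in\Phi_{1/o}$.

Suppose that $z\in L$ has order $p$ and that $z-1$ has $\Phi$-weight larger
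than $1/p$. Filter the bar complex computing
$H_*(L,k)=\operatorname{Tor}^{kL}_*(k,k)$ by total $\Phi$-weight. Its graded
complex computes $\operatorname{Tor}^{T(N)}_*(k,k)$, which by \eqref{eq:T} has
weights at most $n$ in degree $2n$. Thus every $2n$-cycle of weight larger than
$n$ is a boundary. But $H_{2n}(\spann z,k)$ is spanned by a cycle which is
homogeneous of degree $np$ in $z-1$. So the restriction
$H^{2n}(L,k)\to H^{2n}(\spann z,k)$ is zero for all $n>0$. This is impossible,
since $H^*(\spann z,k)$ is a finite $H^*(L,k)$-module~\cite{Evens}.

Hence $l-1$ has $\Phi$-weight at most $1/p$ for all $1\ne l\in L$. If $z$ has
order $p$, then $(z,l)-1$ has weight larger than $1/p$, so $(z,l)=1$. Thus $L$
is $p$-central, and $kL_{\ge w}\subseteq\Phi_w$.

For the converse let $w_i$ be the weight of $x_i-1$ in $kL$, and let
$\mu=\min_io_iw_i>0$. Then $\Phi_w\subseteq kL_{\ge\mu w}$. Suppose that
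$\mu=o_iw_i<1$. By (W1), $(x_i-1)^{*\,o_i}$ has weight exactly $\mu$ in $kL$,
contradicting \eqref{eq:up}. So $\Phi_w=kL_{\ge w}$.

(2) By (1) and (W3), $k\otimes\Omega_1(L)\cong k\otimes E$. By \eqref{eq:mult},
an element $h\in H$ acts on $B/I^2$ as $\Inn(gv)$, where $g$ lies in the
corresponding coset of $N$ and $v\in B^\times$. Since $v$ acts trivially on
$T(N)$, the isomorphism is $G/N$-equivariant.

(3) By (1), the filtered algebras $kN/kN_{>1/p}$ and $kL/kL_{>1/p}$ are
isomorphic, and hence so are their largest commutative quotients. By (W2), the
Hilbert series of $kN/\Delta(N')kN$ is that of $T(N)$ divided by that of
$T(N')$. So the Hilbert series of $T(N')$ and $T(L')$ agree in all weights up
to $1/p$. By \eqref{eq:T}, these terms determine the orders of the cyclic
factors.
\end{proof}

Let $N\unlhd G$ be $p$-central. We call an ideal $I$ of $A$
\defn{$N$-regular} if $I\cap kN$ has generators $y_1,\dots,y_d\in kZ(N)$ such
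that:
\begin{itemize}
\item for the filtration by powers of $I\cap kN$, we have
$\gr kN=(\gr_0kN)[y_1,\dots,y_d]/(y_1^p,\dots,y_d^p)$;
\item the $y_i$ include the elements $z-1$, for $z$ in a basis of some subgroup
between $\Omega_1(N')$ and $\Omega_1(N)$.
\end{itemize}
The ideal $\Delta(\Omega_1(N))A$ is an example. Since $kN$ is free over the
group algebras of its subgroups, regularity passes to normal subgroups of $G$
between $Z(N)$ and $N$. For the same reason, if $R\coloneqq kZ(N)$ and
$\ff\coloneqq I\cap R$, then
\begin{equation}\label{eq:R}
\gr R=(R/\ff)[y_1,\dots,y_d]/(y_1^p,\dots,y_d^p).
\end{equation}
Given independent elements $z_1,z_2,\dots$ of $\Omega_1(N')$, a change of basis
allows us to assume that $y_i=z_i-1$. Multiplication by $y_i$ is injective on
$\gr_0R$ and on $\gr_1R$.

\begin{lemma}\label{lem:centre}
Let $I$ be $N$-regular. If $a\in kN$ is central modulo $\ff^3kN$, then
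$a\in R+\ff^2kN$.
\end{lemma}

\begin{proof}
Write $a=\sum a_gg$, with $a_g\in R$ and $g$ in a transversal of $Z(N)$. If $g$
is not central, choose $c$ such that $z=(c,g)$ has order $p$. Conjugation by
$c$ shows that $(z-1)a_g\in\ff^3$. Hence $a_g\in\ff^2$.
\end{proof}

From now on we fix a maximal elementary abelian normal subgroup $E$ of $G$, and
put $N_0\coloneqq C_G(E)$ and $I_G\coloneqq\Delta(E)A$. We say that $(N,L)$ is
\defn{$I$-matched} if it becomes $(I,N)$-aligned after conjugating $H$ by a
suitable unit.

\begin{theorem}\label{thm:central}
There is a $p$-central $L_0\unlhd H$ such that, with
$I_H\coloneqq\Delta(\Omega_1(L_0))A$:
\begin{enumerate}
\item $(N_0,L_0)$ is both $I_G$-matched and $I_H$-matched;
\item $\Delta(Z(N_0))A=\Delta(Z(L_0))A$;
\item each of $I_G$ and $I_H$ is both $N_0$-regular and $L_0$-regular.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Apply Lemma~\ref{lem:first} and Proposition~\ref{prop:step} along a chief
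series from $G$ to $N_0$. This gives an $I_G$-matched pair $(N_0,L_0)$. By
Proposition~\ref{prop:partner}, $L_0$ is $p$-central and
$L_0=C_H(\Omega_1(L_0))$. The same descent, started from $H$, gives an
$I_H$-matched pair with second member $L_0$. Its first member is $N_0$, by
\eqref{eq:ideal}.

(2) Align the pair for $I_G$ and put $Z=Z(N_0)$. The elements of
$\theta(kZ(L_0))$ are central in $kN_0$ modulo $I_G^4$. By
Lemma~\ref{lem:centre}, $\theta$ induces an algebra homomorphism
\begin{equation}\label{eq:centres}
kZ(L_0)\longrightarrow kZ/\Delta(E)^2kZ .
\end{equation}
Hence $\Delta(Z(L_0))\subseteq\Delta(Z)A$. The other inclusion follows by
symmetry. In particular $|Z(L_0)|=|Z|$.

(3) By symmetry, it suffices to show that $I_G$ is $L_0$-regular. By
\eqref{eq:centres}, the isomorphism $T(L_0)\cong T(N_0)$ sends the generators
of $T(Z(L_0))$ into $T(Z)$. By dimension it sends $T(Z(L_0))$ onto $T(Z)$.
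Therefore \eqref{eq:centres} is surjective.

Let $z\in\Omega_1(L_0')$. The image of $\theta(z)$ in $k[N_0/E]$ lies in
$k[Z/E]$ and is a product of commutators of units. By Lemma~\ref{lem:log} it is
a group element $nE$. Both $\theta(z)-1$ and $I_G\cap kN_0$ have weight at
least $1/p$, so $n\in E$. Thus $z-1\in I_G$.

Let $z$ run through a basis of $\Omega_1(L_0')$. By (W3), the elements
$\theta(z)-1$ are independent in
$\Delta(E)kN_0/\Delta(E)\Delta(N_0)=k\otimes E$. Using the surjectivity of
\eqref{eq:centres}, complete the $z-1$ to elements
$y_1,\dots,y_d\in kZ(L_0)\cap I_G$ whose images form a basis of this space.
Their classes in $\gr kL_0=\gr kN_0$ are obtained from a basis of $E$ by an
invertible matrix over the central subalgebra $k[Z/E]$. This gives the required
form of $\gr kL_0$, and the $y_i$ generate $I_G\cap kL_0$ by Nakayama's lemma.
\end{proof}

\section{Descent to a metabelian subgroup}\label{sec:meta}

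Let $N$ be $p$-central. For $g\in N$, the commutators $(c,g)$ which lie in
$\Omega_1(N)$ form a subgroup $E_g$ of $\Omega_1(N')$. We call $g$ a
\defn{reflection} if $|E_g|\le p$. We call $N$ \defn{terminal} if the
centraliser in $N$ of the set of reflections is $Z(N)$.

\begin{lemma}\label{lem:terminal}
A terminal group $N$ is a central product of an abelian group and of
two-generated groups with metacyclic central quotient. In particular $N'$ is
abelian.
\end{lemma}

\begin{proof}
For $g\in N$ let $p^{n(g)}$ be the largest order of a commutator $(c,g)$, and
let $C_j$ be the centraliser of $g$ modulo $\Omega_j$. The map $c\mapsto(c,g)$
embeds $C_j/C_{j-1}$ in $\Omega_j/\Omega_{j-1}$. By \eqref{eq:power}, the
$p^{j-1}$-th power map embeds the image in $E_g$. So a reflection $g$ has at
most $p^{n(g)}$ conjugates.

Choose a reflection $g$ with $n=n(g)$ maximal. If $n=0$, then $N$ is abelian.
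Otherwise $g^{p^{n-1}}$ is not central, so it fails to commute with some
reflection $c$. By \eqref{eq:power}, $(c,g)$ has order $p^n$. Put
$X=\spann{c,g}$ and $C=C_N(X)$. Then $|N:C|\le p^{2n}$. The elements $c^ig^j$
with $0\le i,j<p^n$ act on the pair $(g,c)$ in distinct ways, again by
\eqref{eq:power}. Hence
\[
N=XC,\qquad X=\spann c\spann gZ(X).
\]
A product of two cyclic $p$-groups is metacyclic for odd
$p$~\cite[III.11.5]{Huppert}. So $X/Z(X)$ is metacyclic. Then $X'$ is cyclic
modulo $X'\cap Z(X)$, and hence abelian.

If $xy$ is a reflection of $N$, with $x\in X$ and $y\in C$, then $y$ is a
reflection of $C$. So an element of $C$ which centralises the reflections of
$C$ is central in $N$. Thus $C$ is terminal, and we conclude by induction.
\end{proof}

\begin{lemma}\label{lem:second}
Let $N\unlhd G$ be $p$-central and not terminal. Then there is $N_1\unlhd G$ of
index $p$ in $N$, containing $Z(N)$, which is admissible for every
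$(I,N)$-aligned pair $(N,L)$ such that $I$ is $N$-regular.
\end{lemma}

\begin{proof}
Put $Z=Z(N)$. The centraliser in $N$ of the reflections is normal in $G$. It
therefore contains an element $w$ such that $wZ$ is central of order $p$ in
$G/Z$. Then $C_N(w)\unlhd G$, and $(w,N)\le\Omega_1(N)$ by \eqref{eq:power}.
Choose $N_1\ge C_N(w)$ and take $Y=Z$.

For $g\in N$ put $C_g=\{c\in N:(c,g)\in Z\}$ and $\kappa(c)=(c,g)$. Under
conjugation, $B$ is a direct sum of the modules induced from the $C_g$-modules
$Rg\cong R$, on which $c$ acts as multiplication by $\kappa(c)$. Let
$g\notin N_1$. Then $g$ does not commute with $w$, so it is not a reflection.
In \eqref{eq:R} we may therefore assume that
\[
y_1=\kappa(w)-1,\qquad y_2=\kappa(c_2)-1\quad\text{for some }c_2\in C_g .
\]
If $a=\sum a_gg$ commutes with $w$ modulo $I^2$, then $y_1a_g\in\ff^2$, so
$a_g\in\ff$. This proves (D3).

Let $\delta$ be a derivation of $(B,*)$. By \eqref{eq:defect} and
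Lemma~\ref{lem:centre}, $\delta(kZ)\subseteq kZ+I^2$. This gives (D1), and also
$\delta_\lambda(kZ)\subseteq I^2$ for $\lambda\neq0$.

Put $m=4$ if $\delta(I)\subseteq I$, and $m=3$ otherwise. By \eqref{eq:defect},
$n\mapsto\delta_\lambda(n)n^{-1}$ is a cocycle with values in $B_\lambda$
modulo $I^m$. For (D2) it remains to show that it is a coboundary modulo
$I^{m-2}$ when $\lambda\ne0$. By Shapiro's lemma, it suffices to show that for
$g\notin N_1$ every cocycle $\alpha\colon C_g\to R/\ff^m$ is a coboundary
modulo $\ff^{m-2}$.

For $z\in Z$ and $c\in C_g$, the identity $\alpha(zc)=\alpha(cz)$ gives
$(\kappa(c)-1)\alpha(z)=0$. No non-zero element of $\gr R$ of degree at most
$2$ is killed by both $y_1$ and $y_2$. So $\alpha(z)\in\ff^{m-1}$. As $w$ is
central modulo $Z$, comparing $\alpha(cw)$ with $\alpha(wc)$ now gives
\begin{equation}\label{eq:koszul}
(\kappa(c)-1)\,\alpha(w)\equiv y_1\,\alpha(c)\pmod{\ff^{m-1}}
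\qquad(c\in C_g).
\end{equation}
Coboundaries change $\alpha(w)$ by arbitrary multiples of $y_1$. So we may
assume that $\alpha(w)\in\ff^j$, that its class in $\gr_jR$ does not involve
$y_1$, and that either $j=m-2$, or $j<m-2$ and this class is non-zero.

In the second case, \eqref{eq:koszul} with $c=c_2$ gives
$\alpha(c_2)\in\ff^j$ and $y_2\alpha(w)=y_1\alpha(c_2)$ in $\gr_{j+1}R$. This
is impossible, as $j\le1$. So $j=m-2$. For any $c$, \eqref{eq:koszul} now shows
that $\alpha(c)\in\ff^{m-3}$, and that the class of $y_1\alpha(c)$ in
$\gr_{m-2}R$ does not involve $y_1$. That class is therefore zero, and
$\alpha(c)\in\ff^{m-2}$.
\end{proof}

\begin{theorem}\label{thm:meta}
There are terminal groups $N\le N_0$ and $L\le L_0$, normal in $G$ and in $H$
respectively, such that $(N,L)$ is both $I_G$-matched and $I_H$-matched.
\end{theorem}

\begin{proof}
Consider the pairs which are matched for both ideals and satisfy
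$Z(N_0)\le N\le N_0$. By \eqref{eq:ideal} and Theorem~\ref{thm:central}(2),
this condition is equivalent to $Z(L_0)\le L\le L_0$. The pair $(N_0,L_0)$ is
one of them. Choose one of least order.

Suppose that $N$ is not terminal. Both ideals are $N$-regular, so the subgroup
$N_1$ of Lemma~\ref{lem:second} is admissible for both.
Proposition~\ref{prop:step} gives a partner of $N_1$ for each ideal, and the
two partners coincide by \eqref{eq:ideal}. This contradicts minimality. By
symmetry $L$ is terminal too.
\end{proof}

\section{The last abelian layer}\label{sec:abelian}

Theorem~\ref{thm:meta} already gives $G/N\cong H/L$. To go further we need a
retraction from the units of a commutative group algebra to the group.

Let $X$ be a finite abelian $p$-group and put $V(kX)=1+\Delta(X)$. Let
$\partial\colon WX\to WX\otimes_{\ZZ}X$ be the derivation
$x\mapsto x\otimes x$. By the \defn{constant term} of an element of
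$WX\otimes X$ we mean its coefficient in $W\otimes X$ at the basis element $1$
of $WX$. Elements of the form $\partial a$ have constant term zero. For
$u\in V(kX)$ with a lift $\hat u\in WX$, let $r(u)$ be the constant term of
$\hat u^{-1}\partial\hat u$.

\begin{lemma}\label{lem:reg}
The map $r\colon V(kX)\to W\otimes X$ is a well-defined
$\operatorname{Aut}(X)$-equivariant homomorphism, and $r(x)=1\otimes x$ for
$x\in X$. Moreover:
\begin{enumerate}
\item $r$ vanishes on $1+\Delta(\Omega_1(X))^2kX$;
\item if $X^{p^j}=1$ and $u_1,\dots,u_n\in V(kX)$ generate the algebra $kX$,
then the $r(u_i)$ span $W\otimes(X/\Omega_{j-1}(X))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two lifts differ by a factor $1+pv$. Its logarithmic derivative is
$\partial\log(1+pv)$, because $p^n/n\in W$. This proves that $r$ is well
defined, and the rest of the first assertion is clear.

(1) The group in question is generated by the reductions of the elements $1+a$,
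where $a=stf$ with $s,t\in\{e-1:e\in\Omega_1(X)\}$ and $f\in WX$. It suffices
to show that each $a^{n-1}\partial a$ lies in the image of $\partial$. This is
clear for $n<p$. Let $n\ge p$. The elements $s^p$ and $t^p$ are divisible by
$p$ in $W\Omega_1(X)$, and $\partial(W\Omega_1(X))$ is killed by $p$. Hence
$a^{n-1}\partial a=(st)^nf^{n-1}\partial f$. Since
$2\lfloor n/p\rfloor\ge v_p(n)+1$, we have $(st)^n=npb$ with
$b\in W\Omega_1(X)$. Therefore $a^{n-1}\partial a=\partial(pbf^n)$.

(2) Let $\ell\colon V(kX)\to\Delta(X)/\Delta(X)^2=k\otimes X$ be the linear
part. For $x\in X$ consider the curve of units $u=(1-cx)/(1-c)$, with
$c\in k\setminus\{1\}$. These curves generate a closed subgroup of the
connected algebraic group $V(kX)$~\cite[7.5]{Humphreys}. Their tangent vectors
at $1$ span $\Delta(X)$, so they generate $V(kX)$. If $x$ has order $o$ and
$\hat c\in W$ lifts $c$, then
\[
\ell(u)=\frac{-c}{1-c}\otimes x,\qquad
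r(u)=\frac{-\hat c^{\,o}}{1-\hat c^{\,o}}\otimes x .
\]
So, after projection to $k\otimes(X/\Omega_{j-1}(X))$, the map $r$ equals
$\ell$ followed by the $p^j$-th power map on coefficients. As the $\ell(u_i)$
span $k\otimes X$, the claim follows.
\end{proof}

The lemma says nothing about the layers of smaller order. We make up for this
by using maps in both directions, which is why two ideals were carried along.

\begin{theorem}\label{thm:abelian}
Let $(N,L)$ be as in Theorem~\ref{thm:meta}. Then $G/N'\cong H/L'$.
\end{theorem}

\begin{proof}
Put $Q=G/N$. In each of the two alignments, the identification of $H/L$ with
$Q$ is the reduction of a conjugate of $H$ modulo $\Delta(N)A$. So the two
identifications differ by conjugation with a unit of $kQ$ normalising $Q$. By
Coleman's lemma~\cite{Coleman} this is an inner automorphism of $Q$. After a
further conjugation by an element of $G$, we may assume that they coincide.

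Write $M=N/N'$ and $\tilde M=L/L'$ additively. They are $Q$-modules, with
extension classes $c\in H^2(Q,M)$ and $\tilde c\in H^2(Q,\tilde M)$.

Let $X=M/p^jM$ and let $\bar G$ be the corresponding quotient of $G/N'$. Use
the alignment for $I_G$. The image of $E$ in $X$ lies in $\Omega_1(X)$. By
\eqref{eq:mult}, $h\mapsto\pi_{hL}(h)$ therefore defines a homomorphism over
$Q$,
\[
H\longrightarrow\bar G\cdot V(kX)\big/\bigl(1+\Delta(\Omega_1(X))^2kX\bigr).
\]
By Lemma~\ref{lem:reg}, the rule $gu\mapsto g\,r(u)$ is a homomorphism from the
right-hand side to the push-out of $\bar G$ along $X\to W\otimes X$. We obtain
a $Q$-homomorphism $\tilde M\to W\otimes X$ which sends $\tilde c$ to the image
of $c$.

Put $U_j=W\otimes M/p^jM$ and $\tilde U_j=W\otimes\tilde M/p^j\tilde M$, and
let $\rho_j\colon\tilde U_j\to U_j$ be the $W$-linear extension. The ideal
$I_H$ similarly gives $\sigma_j\colon U_j\to\tilde U_j$. Call the quotient of a
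module by its $p^{j-1}$-torsion its top. By Lemma~\ref{lem:reg}(2), both maps
are surjective on tops.

We show by induction that $U_j\cong\tilde U_j$ as $WQ$-modules. The case $j=0$
is trivial. Fitting's lemma for $\rho_j\sigma_j$ and $\sigma_j\rho_j$ gives
\[
U_j=P\oplus K,\qquad\tilde U_j=\tilde P\oplus\tilde K,
\]
where $\rho_j$ maps $\tilde P$ isomorphically onto $P$ and the composites are
nilpotent on $K$ and $\tilde K$. The composites are bijective on tops, so
$p^{j-1}K=p^{j-1}\tilde K=0$. The induction hypothesis then reads
\[
P/p^{j-1}P\oplus K\cong\tilde P/p^{j-1}\tilde P\oplus\tilde K .
\]
The Krull--Schmidt theorem gives $K\cong\tilde K$, and so $U_j\cong\tilde U_j$.

For large $j$ we get $W\otimes M\cong W\otimes\tilde M$. This isomorphism is
defined over a finite unramified extension of $\ZZ_p$, so
$M^n\cong\tilde M^n$ for some $n\ge1$. Hence $M\cong\tilde M$ as $Q$-modules.

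Keep $j$ large. Compose the restrictions of $\rho_j$ and $\sigma_j$ to
$\tilde M$ and $M$ with an additive retraction $W/p^j\to\ZZ/p^j$. We obtain
$Q$-homomorphisms $\rho\colon\tilde M\to M$ and $\sigma\colon M\to\tilde M$
with $\rho_*\tilde c=c$ and $\sigma_*c=\tilde c$. Take the Fitting
decompositions $M=P\oplus K$ and $\tilde M=\tilde P\oplus\tilde K$ for their
composites. The classes $c$ and $\tilde c$ are fixed by the composites, so
their components in $H^2(Q,K)$ and $H^2(Q,\tilde K)$ vanish. Also
$K\cong\tilde K$, by Krull--Schmidt. The sum of $\rho|_{\tilde P}$ and any
isomorphism $\tilde K\to K$ is an isomorphism $\tilde M\to M$ sending
$\tilde c$ to $c$. So the two extensions of $Q$ are isomorphic.
\end{proof}

\section{Arbitrary fields}\label{sec:fields}

\begin{theorem}\label{thm:final}
Let $F$ be a field of characteristic $p>2$ and let $G$ and $H$ be finite
$p$-groups with $FG\cong FH$. Then there are normal subgroups $N$ of $G$ and
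$L$ of $H$ such that
\[
N'\cong L'\ \text{ is abelian},\qquad G/N'\cong H/L'.
\]
Each of $N$ and $L$ is a central product of an abelian group and of
two-generated groups with metacyclic central quotient. Given a maximal
elementary abelian normal subgroup $E$ of $G$, one can take $N\le C_G(E)$.
\end{theorem}

\begin{proof}
The isomorphisms between the two group algebras are the points of an affine
scheme of finite type over $\Fp$. It has a point over $F$, so by the
Nullstellensatz it has one over $k$. Take $(N,L)$ from Theorem~\ref{thm:meta}.
Lemma~\ref{lem:terminal} gives the structure of $N$ and $L$, and shows that
$N'$ and $L'$ are abelian. Since $\Omega_1(N)=E$,
Proposition~\ref{prop:partner}(3) gives $N'\cong L'$.
Theorem~\ref{thm:abelian} gives $G/N'\cong H/L'$.
\end{proof}

\begin{corollary}\label{cor:final}
Let $F$, $G$, $H$ and $E$ be as in Theorem~\ref{thm:final}.
\begin{enumerate}
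\item The derived lengths of $G$ and $H$ differ by at most one.
\item If $C_G(E)$ contains no non-abelian terminal normal subgroup of $G$, then
$G\cong H$. This holds if $C_G(E)$ is abelian, and in particular if $G$ has
exponent $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $G/N'$ has derived length $d$, then $G$ and $H$ have derived length $d$ or
$d+1$. In~(2) we have $N'=1$, and hence $L'=1$. If $G$ has exponent $p$, then
$C_G(E)=E$ by Alperin's theorem.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

\subsection*{What remains of the problem}

The descent stops at reflections for a concrete reason. If $g$ is a reflection,
there is no second element $y_2$ in the proof of Lemma~\ref{lem:second}. In a
two-generated group of class two with derived subgroup $\spann z$, the
corresponding cocycle is, informally, $\ad(g)/(z-1)$. It is neither inner nor
small. By Theorem~\ref{thm:final}, a counterexample of odd order must contain a
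non-abelian terminal normal subgroup $N$, and the two groups must be different
extensions of $G/N'$ by $N'$. We do not know whether this happens, nor whether
the error of one in Corollary~\ref{cor:final} can occur.

\subsection*{Characteristic two and restricted Lie algebras}

For $p=2$, multiplication by $z-1$ is no longer injective in degree one, and
the proof of Lemma~\ref{lem:first} breaks down. The groups of~\cite{GLMdR} are
metabelian and do have isomorphic quotients by abelian normal subgroups. We do
not know whether that is always so for $2$-groups.

The argument does not apply to the algebras of~\cite{GM} either. A character of
a $p$-group defines a diagonalisable derivation, and
Proposition~\ref{prop:step} depends on this. The corresponding derivations of a
restricted enveloping algebra are nilpotent.

\subsection*{Origins of the method}

The passage from characters of a grading group to diagonalisable derivations is
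due to Assem and de la Pe\~na~\cite{AdlP}. See~\cite{BRyD} for the resulting
tori in the first Hochschild cohomology. The use of Shapiro's lemma in
Lemma~\ref{lem:second} is a truncated form of the usual centraliser
decomposition of the Hochschild cohomology of a group algebra. Recovering an
extension by retracting units onto an abelian normal subgroup goes back to
Whitcomb~\cite{Whitcomb}, who did so over the integers.

\end{document}
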